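\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{convention}[equation]{Convention}
\newtheorem{recollection}[equation]{Recollection}
\newtheorem{construction}[equation]{Construction}
\newtheorem{warning}[equation]{Warning}

\newcommand{\Gm}{{\mathbf{G}_{\mathrm{m}}}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\E}{\mathrm{E}}
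\newcommand{\Ho}{\mathrm{H}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Sph}[1]{\mathrm{S}^{#1}}
\newcommand{\KMW}{\mathrm{K}^{\mathrm{MW}}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\re}{\mathrm{r}_{\RR}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\title{On the $\Gm$-James Splitting \& the $\PP^1$-EHP sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $\Gm$-loop space of the motivic sphere $\A^{n+1}\sm 0\simeq\Sigma_{\Gm}\Sph{2n,n}$. Over every field we prove a splitting
\[
\PP^1\wedge\Omega_{\Gm}\Sigma_{\Gm}\Sph{2n,n}\simeq\bigvee_{m\geq1}\PP^1\wedge\Sph{2nm,nm}.
\]
For these spheres, this is the motivic version of Hill's signed James Splitting that Devalapurkar and Haine asked for. When $-1$ is a square we identify the space itself: it is the James construction $\Omega\Sigma\Sph{2n,n}$. This holds integrally and in all characteristics, and extends the exotic periodicity of Asok, Bachmann, and Hopkins from $n=1$ to all $n$. Over such fields we deduce $2$-local EHP fiber sequences for $\Gm$-suspension, valid in all degrees, and an EHP spectral sequence converging to the $\PP^1$-stable motivic stems.
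\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

James proved that for a pointed connected space $V$, the space $\Omega\Sigma V$ is the free monoid $\J V$, and that $\Sigma\J V\simeq\bigvee_{m\geq1}\Sigma V^{\wedge m}$. From this he obtained $2$-local fiber sequences
\begin{equation}\label{eq:classical}
\Sph{m}\longrightarrow\Omega\Sph{m+1}\longrightarrow\Omega\Sph{2m+1}
\end{equation}
\cite{James1,James2}. They assemble into the EHP spectral sequence, which describes the passage from unstable to stable homotopy groups one suspension at a time.

Motivic stabilization is with respect to $\PP^1\simeq\Sph1\wedge\Gm$, so there are two suspensions to understand. For $\Sph1$, the results of James were carried over by Wickelgren and Williams \cite{WW}, by Asok, Wickelgren, and Williams \cite{AWW}, and by Devalapurkar and Haine \cite{DH}. These arguments say nothing about $\Gm$, which is not a suspension and whose loops cannot be concatenated.

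Devalapurkar and Haine suggest what to expect \cite[\S2.2]{DH}. Over $\RR$, the scheme $\Gm$ realizes to the sign circle. Hill showed that the signed loop space of a signed suspension splits after smashing with the regular representation sphere, and that the summands are smash products of norms with at most one further factor \cite{Hill}. This leads them to raise the question of whether $\Omega_{\Gm}\Sigma_{\Gm}X$ splits after a $\PP^1$-suspension. The quadratic norm of $\Sph{2n,n}$ is $\Sph{4n,2n}$, so for $X=\Sph{2n,n}$ the expected statement is the following.

\begin{theorem}[$\Gm$-James Splitting; Theorem~\ref{thm:splitting}]\label{intro:splitting}
Let $k$ be a field and $n\geq1$. There is an equivalence of pointed motivic spaces over $k$
\[
\PP^1\wedge\Omega_{\Gm}\Sigma_{\Gm}\Sph{2n,n}\simeq\bigvee_{m\geq1}\PP^1\wedge\Sph{2nm,nm}.
\]
\end{theorem}

The factor $\Gm$ of $\PP^1$ is needed: if $k\subset\RR$ and $n$ is even, then no number of simplicial suspensions gives such a splitting (Proposition~\ref{prop:sharp}). When $-1$ is a square, however, much more is true.

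\begin{theorem}[$\Gm$-James Model; Theorem~\ref{thm:model}]\label{intro:model}
Let $k$ be a field in which $-1$ is a square and $n\geq1$. There is an equivalence
\[
\Omega\Sigma\Sph{2n,n}\simeq\Omega_{\Gm}\Sigma_{\Gm}\Sph{2n,n}
\]
compatible with the unit maps from $\Sph{2n,n}$.
\end{theorem}

Thus $\Omega^{1,0}\Sph{2n+1,n}\simeq\Omega^{1,1}\Sph{2n+1,n+1}$. For $n=1$ and any field of characteristic $0$, this shift of weights is the \emph{exotic periodicity} discovered by Asok, Bachmann, and Hopkins \cite[Theorem 2]{ABH22}. Their comparison map comes from the group structure on $\Sph{3,2}\simeq\SL_2$. A general $\Sph{2n+1,n+1}$ has no multiplication, and the main difficulty is to produce any comparison map at all.

Our last result is the analogue of \eqref{eq:classical} for $\PP^1$-stabilization. Write $Q_m=\Sph{m,\lceil m/2\rceil}$; this is the motivic homotopy type of the split affine quadric of dimension $m$. Then $Q_{m+1}$ is $\Sph1\wedge Q_m$ for $m$ odd and $\Gm\wedge Q_m$ for $m$ even. Accordingly, put $\Omega_m=\Omega$ for $m$ odd and $\Omega_m=\Omega_{\Gm}$ for $m$ even.

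\begin{theorem}[$\PP^1$-EHP sequence; Theorem~\ref{thm:EHP} \& Corollary~\ref{cor:SS}]\label{intro:EHP}
Let $k$ be a field in which $-1$ is a square. For each $m\geq2$ the unit map extends to a $2$-local fiber sequence
\[
Q_m\longrightarrow\Omega_mQ_{m+1}\longrightarrow\Omega_mQ_{2m+1}.
\]
For each weight $w\geq0$ these give a convergent spectral sequence
\[
E^1_{m,s}=\pi_{s+m+1,\,w+\lceil(m+1)/2\rceil}(Q_{2m+1})_{(2)}\Longrightarrow\pi_{s,w}(\mathbf{1})_{(2)}\qquad(m\geq0,\ s\geq w),
\]
where $\mathbf 1$ is the motivic sphere spectrum.
\end{theorem}

The fiber sequences with $m$ odd are the simplicial ones of \cite{WW}; those with $m$ even are new. Simplicial EHP sequences alone lead only to the $\Sph1$-stable stems. The Freudenthal theorem of \cite{ABH23} bounds the fiber of $\PP^1$-suspension, and Bachmann \cite{Bac19} and Bachmann--Hopkins \cite{BH} use affine Grassmannians to compute the homology of the $\Gm$-loop spaces considered here. Theorems~\ref{intro:model} and~\ref{intro:EHP} identify the loop spaces and the fibers themselves.

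\begin{warning}
Our results concern the spheres $\Sph{2n,n}$ over a field. We make no claim about $\Omega_{\Gm}\Sigma_{\Gm}X$ for general $X$, and our equivalences depend on choices. Theorem~\ref{intro:model} is false over $\RR$ for even $n$. We do not know whether it holds over all fields that are not formally real.
\end{warning}

\subsection{Linear overview}

In \S\ref{sec:motive} we show that $\Omega_{\Gm}(\A^{n+1}\sm0)$ is stably cellular and that its Chow ring is a divided power algebra. Consequently, any map from the James construction that is correct on the bottom cell is an equivalence on motives.

The main idea is in \S\ref{sec:model}. To add two $\Gm$-loops in a sphere $Z$, we multiply them pointwise in $\J Z$ and try to compress the result back into $Z$. The obstruction is a Hopf invariant. It factors through the diagonal of $\Gm$, so it is a multiple of the symbol $[-1]$. If $-1=i^2$, then $[-1]=2[i]$, and a commutator cancels the obstruction. This proves Theorem~\ref{intro:model}, and Theorem~\ref{intro:EHP} follows in \S\ref{sec:EHP}.

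In \S\ref{sec:splitting} we prove Theorem~\ref{intro:splitting}. If $-1$ is not a square, we add loops in conjugate pairs, parametrized by a Weil restriction along $k(i)/k$. This step is modeled on the use of norms in \cite{Hill}.

\subsection{Notation \& background}

\begin{notation}
We work in the $\infty$-category $\HH(k)_*$ of pointed motivic spaces \cite{MV}. Brackets denote pointed homotopy classes, $\Sph{a,b}=\Sph{a-b}\wedge\Gm^{\wedge b}$, and $\pi_{a,b}V=[\Sph{a,b},V]$. The functor $\Sigma^\infty$ takes values in motivic $\Sph1$-spectra. We write $\M$ for the Voevodsky motive and $\CH^c=H^{2c,c}(-,\ZZ)$. The map $\rho\colon\Sph0\to\Gm$ picks out $-1$. We write $I(k)\subset\GW(k)$ for the ideal of forms of rank $0$, and $h=1+\langle-1\rangle$. For $k\subset\RR$, we write $\re$ for real realization.
\end{notation}

\begin{notation}
Throughout, we fix $n\geq1$ and put
\[
X=\Sph{2n,n},\qquad Z=\Gm\wedge X\simeq\A^{n+1}\sm0,\qquad Y=\Omega_{\Gm}Z.
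\]
Let $e\colon X\to Y$ be the unit and $\ev\colon\Gm\wedge Y\to Z$ the counit. Let $\sigma\in\widetilde H^{1,1}(\Gm)$, $x\in\CH^n(X)$, and $u=\sigma x\in\widetilde H^{2n+1,n+1}(Z)$ be the standard generators. Define $\gamma\in\CH^n(Y)$ by $\ev^*u=\sigma\gamma$, so that $e^*\gamma=x$.
\end{notation}

\begin{convention}\label{conv:base}
Base change from a perfect field to an extension field commutes with colimits, finite limits, and $\Omega_{\Gm}$ (see \cite[\S2.1]{ABH23}). It therefore suffices to prove Theorem~\ref{intro:splitting} over prime fields, and to construct the equivalence and fiber sequences of Theorems~\ref{intro:model} and~\ref{intro:EHP} over $\QQ(i)$ and finite fields. In particular, $k$ is perfect in all proofs. The ideal $I(k)$ is nilpotent when $k$ is $\QQ(i)$ or finite.
\end{convention}

\begin{recollection}[Morel \cite{Morel}]\label{rec:morel}
\leavevmode
\begin{enumerate}
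\item Motivic localization preserves connectivity, both for spaces and for $\Sph1$-spectra. A connected group in $\HH(k)$ is the loop space of its bar construction. If $V$ is connected, then so is $\Omega_{\Gm}V$, and its homotopy sheaves are the contractions $\pi_j(V)_{-1}$.
\item If $p\geq2$ and $q\geq1$, or if $(p,q)=(1,2)$, then the sheaf $\pi_p(\Sph p\wedge\Gm^{\wedge q})$ is $\KMW_q$. Hence $[\Sph p\wedge\Gm^{\wedge q'},\Sph p\wedge\Gm^{\wedge q}]=\KMW_{q-q'}(k)$, and this group is unchanged by stabilization.
\item In Milnor--Witt K-theory, $[a][a]=[-1][a]$, $[a^2]=h[a]$, and $h\eta=0$. By the first relation, the diagonal $\Gm\to\Gm\wedge\Gm$ becomes homotopic to $\rho\wedge\Gm$ after one simplicial suspension.
\item The twist of $Z\wedge Z$ has class $\tau=-\langle-1\rangle^{n+1}\in\GW(k)$.
\end{enumerate}
\end{recollection}

\begin{recollection}\label{rec:whitehead}
Simply connected motivic spaces, connected motivic groups, and $\PP^1$ are nilpotent, as is a connected fiber of a map of nilpotent spaces. A nilpotent space has a $2$-localization, which localizes its homotopy sheaves and so commutes with $\Omega_{\Gm}$ \cite[\S\S3--4]{AFH}. The \emph{Whitehead Theorem} says that a map $f$ of nilpotent motivic spaces is an equivalence if $\Sigma^\infty f$ is \cite[Theorem 1]{ABH22}.
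\end{recollection}

\section{Recognizing the $\Gm$-loop space}\label{sec:motive}

This section gives a criterion for a map into $Y$ to be an equivalence. The underlying homology computation goes back to Bott \cite{Bott} in topology and to \cite{Bac19,BH} in motivic homotopy theory. We need it integrally and together with $\Sph1$-stable cellularity, so we include a proof that uses only smooth varieties.

\begin{definition}
A motivic $\Sph1$-spectrum is \emph{cellular} if it lies in the localizing subcategory generated by the $\Sigma^\infty\Gm^{\wedge q}$ with $q\geq1$. A pointed motivic space $V$ with a class $\gamma\in\CH^n(V)$ has \emph{divided power type} if $\Sigma^\infty V$ is cellular, $\M(V)\simeq\bigoplus_{m\geq0}\ZZ(nm)[2nm]$, and for each $m$ the class $\gamma^m$ is $m!$ times a generator $\gamma_m$ of $\CH^{nm}(V)\cong\ZZ$.
\end{definition}

For example, $\J X\simeq\Omega\Sigma X$ has divided power type with respect to the class extending $x$. This follows from the simplicial James Splitting \cite[Theorem 1.5]{WW} and the identity $(x_1+\dots+x_m)^m=m!\,x_1\cdots x_m$ on $X^{\times m}$.

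\begin{theorem}\label{thm:divided}
The pair $(Y,\gamma)$ has divided power type.
\end{theorem}

\subsection{Cellular spectra}

The following lemma is an elementary cellular case of Bachmann's conservativity theorem \cite{Bac18}.

\begin{lemma}\label{lem:conservative}
Let $C$ be a connective cellular $\Sph1$-spectrum with $\M(C)=0$. Then $C=0$ in each of the following cases:
\begin{enumerate}
\item The ideal $I(k)$ is nilpotent.
\item The field $k$ is $\QQ$, and $\re(C)[1/2]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $q\geq1$, write $\Pi_j^q(C)=[\Sigma^j\Gm^{\wedge q},C]$, and put $\Pi^0_j(C)=0$. These are $\GW(k)$-modules, and $\eta$ maps $\Pi_j^{q-1}(C)$ to $\Pi_j^q(C)$. Suppose that $C\neq0$. Choose first $j$ and then $q$ minimal such that $N=\Pi_j^q(C)$ is nonzero.

Since $\Pi_l^q(\Gm^{\wedge q'})=0$ for $l<0$, the usual process of killing homotopy classes builds $C$ from cells $\Sigma^l\Gm^{\wedge q'}$ with $l\geq j$ and $q'\geq1$. Let $P_1\to P_0$ be the attaching map of the cells with $l=j+1$. Both $P_0$ and $P_1$ are sums of spectra $\Sigma^j\Gm^{\wedge q'}$. The groups $N$ and $\Hom(\ZZ(q)[q+j],\M(C))$ are the cokernels of the maps induced by $P_1\to P_0$.

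On a summand $\Sigma^j\Gm^{\wedge q'}$, the comparison between these two functors is the surjection $\KMW_{q'-q}(k)\to\mathrm K^{\mathrm M}_{q'-q}(k)$. Its kernel is $I(k)\KMW_{q'-q}(k)$ if $q'\geq q$, and is the image of $\eta$ if $q'<q$. As $\M(C)=0$, we get
\[
N=I(k)N+\eta\,\Pi_j^{q-1}(C)=I(k)N.
\]
This is a contradiction in case (1).

In case (2), the same argument shows that $C/2=0$, because the groups $\Pi_j^q(C/2)$ are killed by $4$ and $I(\QQ)^5=4I(\QQ)^3$. So $N$ is a module over $\GW(\QQ)[1/2]=\ZZ[1/2]\times\ZZ[1/2]$, the two factors being rank and signature. Since $N=I(\QQ)N$, it is a module over the signature factor. The signature part of each $\KMW_l(\QQ)[1/2]$ is free on a power of $[-1]$ or $\eta$, so real realization maps it isomorphically onto $\ZZ[1/2]$. Comparing cokernels again gives $N\cong\pi_j\re(C)[1/2]=0$.
\end{proof}

\begin{corollary}\label{cor:recognition}
Assume that $I(k)$ is nilpotent. Let $f$ be a pointed map between nilpotent spaces of divided power type, with $f^*\gamma=\gamma$. Then $f$ is an equivalence.
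\end{corollary}

\begin{proof}
The Chow groups are torsion free, so $f^*\gamma_m=\gamma_m$ for all $m$. There are no nonzero maps $\ZZ(a)[2a]\to\ZZ(b)[2b]$ with $a\neq b$, so $\M(f)$ is an equivalence. Now apply Lemma~\ref{lem:conservative} to the cofiber of $\Sigma^\infty f$, and use the Whitehead Theorem.
\end{proof}

\subsection{Cells for $\Omega_{\Gm}\SL_r$}

Write $G_r=\Omega_{\Gm}\SL_r$, a connected group in $\HH(k)$. Let $\Quot^d$ be the scheme of quotients of $\mathcal O_{\A^1}^{\oplus r}$ of length $d$. It is smooth of dimension $rd$.

\begin{lemma}\label{lem:quot}
The motivic space $G_r$ is a sequential colimit of spaces equivalent to $\Quot^{rm}$, for $m\geq0$.
\end{lemma}

\begin{proof}
Let $\mathcal G_r$ be the sheaf of matrices $g\in\SL_r(\mathcal O[t^{\pm1}])$ with $g(1)=1$. The singular construction of $\SL_r$ agrees with its motivic localization on smooth affine schemes \cite{AHW}. As observed in \cite{Bac19}, it follows that $\mathcal G_r\to G_r$ is a motivic equivalence.

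Let $\mathcal B$ be the stack on smooth $k$-schemes that classifies vector bundles on $\PP^1$ of rank $r$ and degree $0$, trivialized at $\infty$. By Lindel's theorem \cite{Lindel}, such a bundle is trivial on both standard charts, Zariski-locally on the base. Clutching therefore identifies $\mathcal B$ with the double quotient $K_\infty\backslash\mathcal G_r/K_1$. Here $K_1\subset\GL_r(\mathcal O[t])$ and $K_\infty\subset\GL_r(\mathcal O[t^{-1}])$ are the kernels of evaluation at $1$ and at $\infty$. The group $K_\infty$ acts through the identification of $\mathcal G_r/K_1$ with the degree $0$ part of $\GL_r(\mathcal O[t^{\pm1}])/\GL_r(\mathcal O[t])$. Both kernels are $\A^1$-contractible, by rescaling $t-1$ and $t^{-1}$ respectively. Hence $\mathcal G_r\to\mathcal B$ is a motivic equivalence.

The stack $\mathcal B$ is the increasing union of the open substacks $\mathcal B^m$ of bundles $F$ such that $F^\vee(m)$ is globally generated on each fiber. On $\mathcal B^m$, the first cohomology of $F^\vee(m-1)$ vanishes. So the maps $F(-m\cdot\infty)\to\mathcal O^{\oplus r}$ that induce the given trivialization at $\infty$ form a torsor under a vector bundle over $\mathcal B^m$. Such a map is injective on fibers, and its cokernel has length $rm$ and is supported on $\A^1$. Conversely, every point of $\Quot^{rm}$ arises in this way, uniquely. Thus the total space of the torsor is $\Quot^{rm}$, and $\Quot^{rm}\to\mathcal B^m$ is a motivic equivalence.
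\end{proof}

Let $p_r(c)$ be the number of partitions of $c$ into parts smaller than $r$. The next lemma uses the classical decomposition of $\Quot^d$ by Hermite normal forms.

\begin{lemma}\label{lem:hermite}
There are open subschemes $\A^{rd}\cong U_0\subset U_1\subset\cdots$ exhausting $\Quot^d$ such that $U_c/U_{c-1}$ is a wedge of at most $p_r(c)$ copies of $\Sph{2c,c}$.
\end{lemma}

\begin{proof}
Let $N$ be the universal quotient, and $N_j$ the submodule generated by the first $j$ basis vectors $e_1,\dots,e_j$. Take the common flattening stratification of the modules $N/N_j$. On a stratum, $N_j/N_{j-1}$ is cyclic and locally free of some rank $d_j$, with $\sum d_j=d$. So $N$ has a unique presentation with relations
\[
f_je_j=\sum_{l<j}a_{lj}e_l,\qquad f_j\text{ monic of degree }d_j,\qquad\deg a_{lj}<d_l,
\]
and all such relations occur. The stratum is therefore an affine space of codimension $c=\sum_j(j-1)d_j$, and there are at most $p_r(c)$ strata of codimension $c$.

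The number $c$ is the sum of the ranks of $N/N_1,\dots,N/N_r$, and each of these ranks is upper semicontinuous. So the union $U_c$ of the strata of codimension at most $c$ is open, and the strata of codimension $c$ are disjoint and closed in it. Homotopy purity \cite{MV} finishes the proof.
\end{proof}

For a motive $T$, write $A_c(T)=\Hom(\ZZ(c)[2c],T)$. Replace $\PP^{r-1}$ by the equivalent variety of idempotent matrices $P$ of rank one, pointed by the first coordinate projection $P_0$. The formula
\[
P\longmapsto(1-P+tP)(1-P_0+tP_0)^{-1}
\]
defines a map $\PP^{r-1}\to G_r$. Let $\mathcal L$ be the tautological line bundle, and let $b_l\in A_l(\M(G_r))$ be the image of the class dual to $c_1(\mathcal L)^l$. For a partition $\nu=(\nu_1\geq\nu_2\geq\cdots)$ with parts smaller than $r$, let $b_\nu=b_{\nu_1}b_{\nu_2}\cdots$ be the Pontryagin product. These classes are compatible with the maps $G_r\to G_{r+1}$.

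\begin{prop}\label{prop:bott}
The spectrum $\Sigma^\infty G_r$ is cellular, and the classes $b_\nu$ define an equivalence $\bigoplus_\nu\ZZ(|\nu|)[2|\nu|]\simeq\M(G_r)$.
\end{prop}

\begin{proof}
Cellularity follows from Lemmas~\ref{lem:quot} and~\ref{lem:hermite}. Since $H^{2j+1,j}(k)=0$ for all $j$, the motive of $\Quot^d$ is a finite sum of motives $\ZZ(c)[2c]$. Hence $\M(G_r)\simeq\bigoplus_cA_c\otimes\ZZ(c)[2c]$, where $A_c=A_c(\M(G_r))$ is torsion free of rank at most $p_r(c)$.

Let $K$ be the algebraic K-theory space. The group map $\SL_r\to\Omega K$ induces $G_r\to\Omega_{\Gm}\Omega K\simeq K$. This is a class $\xi\in K^0(G_r)$ that is additive for the group law and restricts to $[\mathcal L]-1$ on $\PP^{r-1}$. Let $s_\nu\in\CH^{|\nu|}(G_r)$ be the characteristic class of $\xi$ given by the monomial symmetric function of type $\nu$. Its pullback along the product map $(\PP^{r-1})^{\times j}\to G_r$ is that symmetric function in the classes $c_1(\mathcal L_1),\dots,c_1(\mathcal L_j)$. So $\langle s_\nu,b_{\nu'}\rangle=\delta_{\nu\nu'}$. The $b_\nu$ with $|\nu|=c$ therefore span a free summand of $A_c$ of rank $p_r(c)$, which must be all of $A_c$.
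\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divided}]
The sphere $Z\simeq\SL_{n+1}/\SL_n$ is the fiber of $\mathrm B\SL_n\to\mathrm B\SL_{n+1}$. By Recollection~\ref{rec:morel}(1), $Y$ is the fiber of $\mathrm BG_n\to\mathrm BG_{n+1}$. That is, $Y$ is the geometric realization of $G_{n+1}\times G_n^{\times\bullet}$. In particular $\Sigma^\infty Y$ is cellular.

By Proposition~\ref{prop:bott}, $\M(G_{n+1})$ is a free right $\M(G_n)$-module on the classes $b_n^m$. Hence $\M(Y)\simeq\bigoplus_m\ZZ(nm)[2nm]$, with basis the images $y_m$ of the $b_n^m$. Since $e^*\gamma=x$, the class $\gamma$ generates $\CH^n(Y)$. Its pullback to $G_{n+1}$ takes the value $\pm1$ on $b_n$. It vanishes on the other $b_\nu$ of degree $n$, because these come from $G_n$. So this pullback is $\pm s_{(n)}$, and
\[
\langle\gamma^m,y_m\rangle=\pm\big\langle(c_1(\mathcal L_1)^n+\dots+c_1(\mathcal L_m)^n)^m,\,b_n^{\otimes m}\big\rangle=\pm m!\,.\qedhere
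\]
\end{proof}

\section{The $\Gm$-James Model}\label{sec:model}

The goal of this section is to prove:

\begin{theorem}[$\Gm$-James Model]\label{thm:model}
If $-1$ is a square in $k$, then $e\colon X\to Y$ extends to an equivalence $\J X\simeq Y$.
\end{theorem}

We first record some immediate consequences. The last one says that the $\PP^1$-suspension map of $\A^n\sm0$ is equivalent to its double simplicial suspension map.

\begin{corollary}\label{cor:model}
If $-1$ is a square in $k$, then:
\begin{enumerate}
\item The space $Y$ is a loop space, and $\Sigma Y\simeq\bigvee_{m\geq1}\Sigma X^{\wedge m}$.
\item For all $j\geq1$ there is an isomorphism of sheaves $\pi_j(\A^{n+1}\sm0)_{-1}\cong\pi_{j+1}(\Sph{2n+1,n})$.
\item There is an equivalence $\Omega_{\PP^1}\Sigma_{\PP^1}(\A^n\sm0)\simeq\Omega^2\Sigma^2(\A^n\sm0)$ compatible with the unit maps.
\end{enumerate}
\end{corollary}

\subsection{Reminder on the James--Hopf map}

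Represent a connected motivic space $V$ by a pointed simplicial presheaf, and form the free monoid $\J V$ sectionwise. Then $\J V\simeq\Omega\Sigma V$ in $\HH(k)_*$, and the inclusion $\E\colon V\to\J V$ is the unit \cite{WW}. The \emph{James--Hopf map} is
\[
\Ho\colon\J V\to\J(V\wedge V),\qquad z_1\cdots z_m\longmapsto\prod_{j=2}^m\prod_{l=1}^{j-1}z_l\wedge z_j.
\]
Reversal of words exchanges the two lexicographic orders on the factors, so the choice between them does not affect the following theorem.

\begin{theorem}[{\cite[Theorem 1.3 \& Corollary 1.4]{WW}}]\label{thm:WW}
Let $V=\Sph p\wedge\Gm^{\wedge q}$ with $p\geq2$. Then
\[
V\xrightarrow{\ \E\ }\J V\xrightarrow{\ \Ho\ }\J(V\wedge V)
\]
is a $2$-local fiber sequence. If the twist of $V\wedge V$ has class $-1$, then it is a fiber sequence without localization.
\end{theorem}

The \emph{assembly map} $\J Z\wedge Z\to\J(Z\wedge Z)$ sends $(z_1\cdots z_m)\wedge z$ to $\prod_l(z_l\wedge z)$. It is adjoint to the smash product of the counit $\Sigma\J Z\to\Sigma Z$ with $Z$. Given $a\in[U,\J Z]$ and $g\in[U,Z]$, let $a\smile g\in[U,\J(Z\wedge Z)]$ be the composite of the diagonal of $U$, the map $a\wedge g$, and assembly. We regard maps to $Z$ as maps to $\J Z$ via $\E$. The identities
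\begin{equation}\label{eq:cartan}
\Ho\circ(a\cdot g)=(\Ho\circ a)\cdot(a\smile g),\qquad(a\cdot a')\smile g=(a\smile g)\cdot(a'\smile g)
\end{equation}
hold strictly on words. They pass to $\HH(k)_*$ because motivic localization preserves finite products.

Let $p_1,p_2\colon Z\times Z\to Z$ be the projections. The commutator $p_1p_2p_1^{-1}p_2^{-1}$ in the group $[Z\times Z,\J Z]$ descends to a map $\omega\colon Z\wedge Z\to\J Z$, the adjoint of the Whitehead square. The next lemma is classical; for the motivic form of (2) see also \cite[\S4]{AWW}.

\begin{lemma}\label{lem:commutator}
\leavevmode
\begin{enumerate}
\item The composite of $\omega\wedge Z$ with assembly is null. In particular, $(\omega\circ v)\smile g$ is null for all $v$ and $g$.
\item We have $\Ho\circ\omega=\E\circ(1-\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map from a product to the smash product has a section after suspension. So both claims may be checked on products of copies of $Z$.

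For (1), the map on $Z^{\times3}$ is the commutator of $p_1\smile p_3$ and $p_2\smile p_3$. It factors through $(z_1,z_2,z_3)\mapsto z_1\wedge z_3\wedge z_2\wedge z_3$. This is null, because $Z$ is a suspension and so has null diagonal $Z\to Z\wedge Z$.

For (2), apply $\Ho$ to the equation $\omega\cdot p_2\cdot p_1=p_1\cdot p_2$. By \eqref{eq:cartan} and (1), we get $(\Ho\circ\omega)\cdot(p_2\smile p_1)=p_1\smile p_2$.
\end{proof}

\subsection{Adding $\Gm$-loops}

We state the key construction in the generality needed for \S\ref{sec:splitting}. Assume that $n\geq2$, and that we are in one of the following two situations.
\begin{itemize}
\item \emph{The integral case:} $-1$ is a square in $k$, so that $\tau=-1$.
\item \emph{The local case:} $k$ is arbitrary, $Z$ and $Y$ stand for their $2$-localizations, and cohomology has coefficients in $\ZZ_{(2)}$.
\end{itemize}
In both cases $Z$ is the fiber of $\Ho\colon\J Z\to\J(Z\wedge Z)$, by Theorem~\ref{thm:WW}.

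\begin{prop}[Addition of loops]\label{prop:addition}
Let $W$ be a pointed motivic space and $f\colon\Gm\wedge W\to Z$ a map. Put $f_{-1}=f\circ(\rho\wedge W)\colon W\to Z$, and define $x_W\in\CH^n(W)$ by $f^*u=\sigma x_W$. Suppose that there is a map $v\colon W\wedge Z\to Z\wedge Z$ with
\begin{equation}\label{eq:hypothesis}
\Sigma(f_{-1}\wedge Z)\simeq\Sigma((1-\tau)\circ v).
\end{equation}
Then there is a pointed map $\mu\colon W\times Y\to Y$ with $\mu^*\gamma=x_W\times1+1\times\gamma$.
\end{prop}

\begin{proof}
Put $U=\Gm\wedge(W\times Y)$. The two projections, followed by $f$ and $\ev$, give maps $U\to Z$ that we denote by $f$ and $g$. Let $q\colon U\to W\wedge Z$ be the map $(t,w,y)\mapsto w\wedge y(t)$.

The class $f\smile g$ is the composite of $\E$ with $(t,w,y)\mapsto f(t,w)\wedge y(t)$. The latter factors through the diagonal of $\Gm$ smashed with $W\wedge Y$. The composite of a map with $\E$ depends only on the suspension of that map, so Recollection~\ref{rec:morel}(3) lets us replace the first $t$ by $-1$. By \eqref{eq:hypothesis},
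\[
f\smile g=\E\circ(f_{-1}\wedge Z)\circ q=\E\circ(1-\tau)\circ v\circ q.
\]
Let $-v$ be the inverse of $v$ with respect to a suspension coordinate of $W\wedge Z$, and put
\[
a=(\omega\circ(-v)\circ q)\cdot f\cdot g\in[U,\J Z].
\]
By \eqref{eq:cartan} and Lemma~\ref{lem:commutator},
\[
\Ho\circ a=\big(\E\circ(1-\tau)\circ(-v)\circ q\big)\cdot(f\smile g)=1.
\]
Hence $a$ lifts to a map $U\to Z$. Let $\mu$ be the adjoint of a lift.

The class $u$ extends to a group map from $\J Z$ to the motivic Eilenberg--Mac Lane space. This extension is additive and kills commutators. Therefore $a^*u=f^*u+g^*u$, which is the formula for $\mu^*\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
By Convention~\ref{conv:base} we may assume that $I(k)$ is nilpotent. By Theorem~\ref{thm:divided} and Corollary~\ref{cor:recognition}, it then suffices to extend $e$ to some map $\J X\to Y$. If $n=1$, then $Y=G_2$ is a group, and the extension exists because $\J X$ is free.

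Let $n\geq2$, and choose $i\in k$ with $i^2=-1$. We apply Proposition~\ref{prop:addition} with $W=X$ and $f$ the identity. The class of $f_{-1}\wedge Z$ in $[X\wedge Z,Z\wedge Z]=\KMW_1(k)$ is
\[
[-1]=h[i]=2[i]=(1-\tau)[i].
\]
So we may take $v=[i]$, and we obtain $\mu\colon X\times Y\to Y$.

The restriction $\mu_0$ of $\mu$ to $*\times Y$ preserves $\gamma$, so it is an equivalence by Corollary~\ref{cor:recognition}. The map $\mu_0^{-1}\circ\mu$ is then adjoint to a pointed map from $X$ to the endomorphism monoid of $Y$, pointed by the identity. Extend this over the free monoid $\J X$ and evaluate at the basepoint of $Y$. We get a map $\varphi\colon\J X\to Y$ with $(\varphi|_X)^*\gamma=x$.

Thus $\varphi|_X\in[X,Y]=[Z,Z]=\GW(k)$ has rank one, and it is a unit because $I(k)$ is nilpotent. Since also $[X,X]=\GW(k)$, we can precompose $\varphi$ with $\J$ of a self-equivalence of $X$ to arrange that $\varphi|_X\simeq e$.
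\end{proof}

\section{The $\PP^1$-EHP sequence}\label{sec:EHP}

In this section we assume that $-1$ is a square in $k$, and deduce Theorem~\ref{intro:EHP}.

\begin{theorem}[$\PP^1$-EHP sequence]\label{thm:EHP}
For each $m\geq2$ there is a $2$-local fiber sequence $Q_m\to\Omega_mQ_{m+1}\to\Omega_mQ_{2m+1}$ whose first map is the unit.
\end{theorem}

\begin{proof}
We first check that $V\to\J V\to\J(V\wedge V)$ is a $2$-local fiber sequence for $V=Q_m$. For $m\geq4$ this is Theorem~\ref{thm:WW}. For $m=2,3$ one combines the proof in \cite{WW} with the nilpotent Whitehead Theorem, as in \cite{ABH22}. We recall the argument.

The diagonal, the stable retraction of $\J V$ onto $V$, and $\Ho$ define a map
\[
\Sigma^\infty\J V_+\longrightarrow\Sigma^\infty V_+\wedge\J(V\wedge V)_+.
\]
It is a $2$-local equivalence by the stable computation in \cite{WW}, which needs only one simplicial suspension coordinate on the sphere $V$. Let $F$ be the fiber of $\Ho$. The displayed map is obtained from $\Sigma^\infty F_+\to\Sigma^\infty V_+$ by taking homotopy orbits for the connected group $\Omega\J(V\wedge V)$. Such orbits preserve the lowest nonzero homotopy sheaf of a connective spectrum. So $\Sigma^\infty F_+\to\Sigma^\infty V_+$ is a $2$-local equivalence, and hence so is its section induced by $V\to F$. Since $V$ and $F$ are nilpotent, $V\to F$ is a $2$-local equivalence.

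If $m$ is odd, then $\J Q_m\simeq\Omega Q_{m+1}$ and $\J(Q_m\wedge Q_m)\simeq\Omega Q_{2m+1}$. If $m$ is even, then $Q_m\wedge Q_m=Q_{2m}$. Theorem~\ref{thm:model} then gives $\J Q_m\simeq\Omega_{\Gm}Q_{m+1}$, compatibly with the units, and $\J Q_{2m}\simeq\Omega_{\Gm}Q_{2m+1}$.
\end{proof}

\begin{corollary}[EHP spectral sequence]\label{cor:SS}
For each $w\geq0$ there is a spectral sequence
\[
E^1_{m,s}=\pi_{s+m+1,\,w+\lceil(m+1)/2\rceil}(Q_{2m+1})_{(2)}\Longrightarrow\pi_{s,w}(\mathbf{1})_{(2)}\qquad(m\geq0,\ s\geq w)
\]
with differentials $d^r\colon E^r_{m,s}\to E^r_{m-r,s-1}$. The group $E^1_{m,s}$ vanishes for $m>2(s-w)+1$, so the filtration of each stem is finite.
\end{corollary}

\begin{proof}
For $m\geq2$ put $D_{m,s}=\pi_{s+m,\,w+\lceil m/2\rceil}(Q_m)_{(2)}$. The colimit of these groups under suspension is $\pi_{s,w}(\mathbf1)_{(2)}$. Theorem~\ref{thm:EHP} gives long exact sequences
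\[
\cdots\to D_{m,s}\to D_{m+1,s}\to E^1_{m,s}\to D_{m,s-1}\to\cdots,
\]
which end with $D_{m,w-1}=0$. The group $E^1_{0,s}$ is $\ZZ_{(2)}$ if $s=w=0$ and vanishes otherwise. So the fiber sequence $Q_3\to Q_2\to\mathrm B\Gm$ gives $D_{2,s}\cong E^1_{0,s}\oplus E^1_{1,s}$. Setting $D_{1,s}=E^1_{0,s}$ and $D_{0,s}=0$ completes an exact couple. The vanishing holds because $Q_{2m+1}$ is $(m-1)$-connected.
\end{proof}

\section{The $\Gm$-James Splitting}\label{sec:splitting}

We now drop the assumption that $-1$ is a square.

\begin{theorem}[$\Gm$-James Splitting]\label{thm:splitting}
Over every field, $\PP^1\wedge Y\simeq\bigvee_{m\geq1}\PP^1\wedge X^{\wedge m}$.
\end{theorem}

Define the \emph{degree} of a map $\varphi\colon\PP^1\wedge X^{\wedge m}\to\PP^1\wedge Y$ to be the integer $\varphi^*\gamma_m\in\CH^{nm}(X^{\wedge m})=\ZZ$, where we suppress suspension isomorphisms. The main step is the following.

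\begin{prop}\label{prop:degreeone}
For each $m\geq1$ there is a map $\PP^1\wedge X^{\wedge m}\to\PP^1\wedge Y$ of degree $1$.
\end{prop}

If $e$ extends over $\J X$, then the simplicial James Splitting provides such maps. This covers the case that $-1$ is a square, and the case $n=1$, where $Y$ is a group. So in \S\S\ref{subsec:weil}--\ref{subsec:hopf} we assume that $n\geq2$ and that $L=k(i)$ is a quadratic extension. In particular, the characteristic is not $2$.

\subsection{Conjugate pairs of loops}\label{subsec:weil}

For $s\in k^\times$, let $D\subset\A^1$ be the closed point $t^2+s^2=0$. We identify $D$ with $\operatorname{Spec}L$ by $t=si$. The value of $s$ will be chosen in Lemma~\ref{lem:hopf}.

\begin{construction}\label{con:weil}
Represent $X$ by the Nisnevich sheaf of sets $\A^n/(\A^n\sm0)$, and let $W$ be the sheaf $U\mapsto X(U\times D)$. Over $L$ we have $W=X\times X$. Let $D_+\wedge X\subset W$ be the subsheaf that becomes $X\vee X$ over $L$. Evaluation at a point of $D$ defines
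\[
\varepsilon\colon D_+\wedge W\to D_+\wedge X,\qquad(d,w)\mapsto(d,w(d)).
\]

Let $U$ be henselian local with maximal ideal $\mathfrak m$. Then $X(U)=(\mathfrak m^{\oplus n})_+$, and $U\times D$ is either henselian local or two copies of $U$. In both cases the stalk of $W/(D_+\wedge X)$ is $((\mathfrak m\otimes_kL)^{\oplus n})_+$. Hence the map to $W$ from the Weil restriction of $\A^n_L$, together with the basis $1,si$ of $L$, induces an isomorphism
\begin{equation}\label{eq:topcell}
X^{\wedge2}=\A^{2n}/(\A^{2n}\sm0)\cong W/(D_+\wedge X).
\end{equation}
\end{construction}

\begin{construction}\label{con:collapse}
Point $\PP^1$ at $\infty$. Nisnevich excision and translation give a collapse map
\[
\theta\colon\PP^1\to\A^1/(\A^1\sm D)\cong\big(\A^1/(\A^1\sm0)\big)\wedge D_+\simeq\PP^1\wedge D_+.
\]
The same construction applies to any finite \'etale subscheme of the affine line over a smooth base, and it commutes with base change. For a single section it gives the identity up to homotopy. Define
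\[
a'\colon\PP^1\wedge W\xrightarrow{\ \theta\ }\PP^1\wedge D_+\wedge W\xrightarrow{\ \varepsilon\ }\PP^1\wedge D_+\wedge X\simeq\Sigma(D_+\wedge Z),
\]
and let $a\colon\PP^1\wedge W\to\Sigma Z$ be the composite of $a'$ with the fold map. We use the same letters for the adjoints $\Gm\wedge W\to\J(D_+\wedge Z)$ and $\Gm\wedge W\to\J Z$. Over $L$ we have $a^*u=\sigma(x_1+x_2)$.
\end{construction}

\begin{lemma}\label{lem:section}
The quotient map $\PP^1\wedge W\to\PP^1\wedge X^{\wedge2}$ has a section.
\end{lemma}

\begin{proof}
The restriction of $a'$ to $\PP^1\wedge D_+\wedge X$ is given by the collapse map for the diagonal section of $\A^1_D$, so it is homotopic to the identity. The sum of $a'$ and the quotient map is therefore an $\Sph1$-stable equivalence
\[
\PP^1\wedge W\to(\PP^1\wedge D_+\wedge X)\vee(\PP^1\wedge X^{\wedge2}).
\]
Both sides are simply connected, so it is an equivalence.
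\end{proof}

\subsection{Spherical classes of degree one}\label{subsec:hopf}

We want to compress $a$ into $Z$ and then apply Proposition~\ref{prop:addition}. Let $T$ be a $(2n-1)$-connected group in $\HH(k)$. Since $n\geq2$, all maps to $T$ from $\Gm\wedge D_+\wedge X$ or its suspension are null. So \eqref{eq:topcell} gives
\begin{equation}\label{eq:toponly}
[\Gm\wedge W,T]\cong[\Gm\wedge X^{\wedge2},T].
\end{equation}
In particular, $\Ho\circ a$ lies in $[\Gm\wedge W,\J(Z\wedge Z)]\cong\KMW_1(k)$.

\begin{lemma}\label{lem:hopf}
The element $s\in k^\times$ can be chosen so that $\Ho\circ a\in(1-\tau)\KMW_1(k)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a split family.} Let $B=\operatorname{Spec}k[\alpha^{\pm1}]$. Construction~\ref{con:collapse}, applied to the two sections $\alpha$ and $-\alpha$ of $\A^1_B$, gives
\[
a'_B\colon B_+\wedge\Gm\wedge(X\times X)\to\J(Z\vee Z).
\]
Its fiber at $\alpha=si$ is the base change of $a'$ to $L$. As in \eqref{eq:toponly}, the class $\Ho\circ a'_B$ factors uniquely through $B_+\wedge\Gm\wedge X\wedge X$. It is therefore given by four components
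\[
\lambda_{jl}\in\KMW_1(B)=\KMW_1(k)\oplus\GW(k)[\alpha],
\]
one for each summand of $(Z\vee Z)^{\wedge2}$. The composite of $a'_B$ with the first projection $\J(Z\vee Z)\to\J Z$ factors through $\E$, so $\lambda_{11}=0$. The image of $\lambda_{12}$ in Milnor K-theory is a unit $c\alpha^r$, with $c\in k^\times$.

\emph{Step 2: the exponent $r$ is odd.} Let $u_1,u_2$ be the additive classes on $\J(Z\vee Z)$ extending the generators of the two summands. Let $u_{jl}$ be the pullback along $\Ho$ of the additive extension of $u_j\times u_l$. The classes $u_j$ have odd degree, so
\[
u_1u_2=u_{12}-u_{21}.
\]
This is immediate on the products $(Z\vee Z)^{\times m}$, which suffices by the James Splitting.

Under $a'_B$, the class $u_j$ pulls back to $\sigma x_j$. So $u_1u_2$ pulls back to $\{-1\}\sigma x_1x_2$. The class $u_{12}$ pulls back to $\pm\{c\alpha^r\}\sigma x_1x_2$. The map $a'_B$ is equivariant for the involution that negates $\alpha$ and exchanges the indices. So $u_{21}$ pulls back to $\pm\{c(-\alpha)^r\}\sigma x_1x_2$, with the same sign. Hence $(-1)^r=-1$ in $k^\times$, and $r$ is odd.

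\emph{Step 3: a transfer.} By naturality, $\Ho\circ a$ is obtained from $\Ho\circ a'$ by folding the two factors $D_+$ of $(D_+\wedge Z)^{\wedge2}$. Fold only the second factor, use \eqref{eq:toponly}, and stabilize with respect to $\PP^1$. The result is a stable map $\mathbf1\to D_+\wedge\Gm$.

Since $D_+$ is self-dual, such maps form the group $\KMW_1(L)$. The identification is by base change to $L$ and projection onto the tautological point of $D_L$. Folding corresponds to the transfer $\operatorname{tr}\colon\KMW_*(L)\to\KMW_*(k)$. This transfer is $\KMW_*(k)$-linear, is the trace transfer on $\GW$ \cite{Hoyois}, and is the norm on Milnor K-theory. Therefore
\[
\Ho\circ a=\operatorname{tr}\Lambda(si),\qquad\text{where}\quad\Lambda=\langle(-2\alpha)^n\rangle\lambda_{12}\in\KMW_1(B).
\]
The unit here is the determinant of $(z,z')\mapsto(z+\alpha z',z-\alpha z')$, which compares \eqref{eq:topcell} with the usual top cell of $X\times X$.

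The forms $\operatorname{tr}\langle1\rangle$ and $\operatorname{tr}\langle i\rangle$ are both $h$, and $i$ has norm $1$. So $\operatorname{tr}[i]$ has trivial image in $k^\times$ and is killed by $\eta$, which forces $\operatorname{tr}[i]=0$. Write $\Lambda=\Lambda(s)+g[\alpha/s]$ with $g\in\GW(k)$. Then
\[
\Ho\circ a=\operatorname{tr}\big(\Lambda(s)+g[i]\big)=h\Lambda(s)=h[cs^r],
\]
where the last equality uses $h\eta=0$. Now take $s=c$. By Step 2, $cs^r=d^2$ for some $d\in k^\times$. Since $1-\tau$ has rank $2$, we get $\Ho\circ a=2h[d]=(1-\tau)h[d]$.
\end{proof}

\begin{lemma}\label{lem:pairs}
For $s$ as in Lemma~\ref{lem:hopf}, there is a pointed map $\mu\colon W\times Y_{(2)}\to Y_{(2)}$ such that $\mu^*\gamma=x_1+x_2+\gamma$ after base change to $L$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:hopf} and~\ref{lem:commutator}, there is a map $v_0\colon\Gm\wedge W\to Z\wedge Z$ with $\Ho\circ\omega\circ v_0=-\Ho\circ a$. Put $b=(\omega\circ v_0)\cdot a$. We claim that $\Ho\circ b=0$.

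By \eqref{eq:toponly}, this can be checked after composing with $\J(Z\wedge Z)\to\Omega^\infty\Sigma^\infty(Z\wedge Z)$. There the order of the letters no longer matters, so
\[
\Ho(yy')=\Ho(y)+\Ho(y')+\bar y\wedge\bar y',
\]
where the bar denotes the image in $\Omega^\infty\Sigma^\infty Z$. A commutator has trivial image, and the claim follows.

By Theorem~\ref{thm:WW}, $b$ lifts $2$-locally to a map $f\colon\Gm\wedge W\to Z_{(2)}$, and $f^*u=a^*u$. It remains to verify \eqref{eq:hypothesis}. By Lemma~\ref{lem:commutator}(1), the factor $\omega\circ v_0$ does not contribute to $\Sigma(f_{-1}\wedge Z)$. So this map is the localization of
\begin{equation}\label{eq:arho}
(a\wedge Z)\circ(\Sigma\rho\wedge W\wedge Z)\colon\Sigma W\wedge Z\to\Sigma Z\wedge Z.
\end{equation}

The twist of $\PP^1\wedge\PP^1$ is homotopic to the involution $t\mapsto-t$ of the first factor. Conjugating $\PP^1\wedge\theta$ by it shows that $\theta\wedge\PP^1\simeq\PP^1\wedge\theta$. Since $\PP^1$ is a smash factor of $Z$, it follows that $\theta\wedge Z\simeq\PP^1\wedge\theta_Z$ for a map $\theta_Z\colon Z\to D_+\wedge Z$. Hence \eqref{eq:arho} is the suspension of
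\[
W\wedge Z\xrightarrow{\ \theta_Z\ }D_+\wedge W\wedge Z\xrightarrow{\ \varepsilon\ }D_+\wedge X\wedge Z\longrightarrow Z\wedge Z,
\]
where the last map is the fold followed by $\rho\wedge X\wedge Z$. Its class in $[D_+\wedge X\wedge Z,Z\wedge Z]=\KMW_1(L)$ is $[-1]=(1-\tau)[i]$. So \eqref{eq:hypothesis} holds with $v=[i]\circ\varepsilon\circ\theta_Z$, and the local case of Proposition~\ref{prop:addition} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:degreeone}]
Write $m=2j+\delta$ with $\delta\in\{0,1\}$. Starting from the basepoint or from $e$, and applying $\mu$ repeatedly, we get a map $W^{\times j}\times X^{\times\delta}\to Y_{(2)}$. Over $L$ its source is $X^{\times m}$, and it pulls $\gamma$ back to $x_1+\dots+x_m$. It therefore pulls $\gamma_m$ back to $x_1\cdots x_m$.

A smash product splits off the product after a suspension. Together with $j$ applications of Lemma~\ref{lem:section}, this gives a section of the quotient map
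\[
\PP^1\wedge(W^{\times j}\times X^{\times\delta})\to\PP^1\wedge X^{\wedge m}.
\]
The resulting map $\PP^1\wedge X^{\wedge m}\to\PP^1\wedge Y_{(2)}$ has degree $\pm1$. An odd multiple of it lifts to a map into $\PP^1\wedge Y$ of odd degree.

On the other hand, Theorem~\ref{thm:model} gives a map of degree $1$ over $L$. This is a map $\PP^1\wedge D_+\wedge X^{\wedge m}\to\PP^1\wedge Y$ over $k$. Its composite with $\theta\wedge X^{\wedge m}$ has degree $2$, as one sees after base change to $L$. An integer combination of the two maps has degree $1$.
\end{proof}

\subsection{Real points}

Over $\QQ$ we must also control real realization. For a smooth pointed real variety $V$, let $\Omega_\RR V$ be the space of pointed maps $\CC^\times\to V(\CC)$ that commute with conjugation. Restricting to the upper unit semicircle identifies $\Omega_\RR V$ with the homotopy fiber of $V(\RR)\to V(\CC)$. Equivariant realization of the counit gives a natural map $\re(\Omega_{\Gm}V)\to\Omega_\RR V$. It is compatible with the map from the complex realization of $\Omega_{\Gm}V$ to $\Omega V(\CC)$.

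\begin{lemma}\label{lem:real}
For $k\subset\RR$, the map $\re(Y)\to\Omega_\RR(\A^{n+1}\sm0)\simeq\Sph n\times\Omega\Sph{2n+1}$ is an equivalence. In particular, $\re(\PP^1\wedge Y)\simeq\bigvee_{m\geq1}\Sph{nm+1}$.
\end{lemma}

\begin{proof}
The sheaf $\mathcal G_r$ from the proof of Lemma~\ref{lem:quot} is an increasing union of affine schemes of finite type. Real realization of such a scheme is its space of real points, even if the scheme is singular. Indeed, real points take Nisnevich squares and abstract blow-up squares to pushouts, and in characteristic $0$ a cdh-sheaf is determined by its values on smooth schemes \cite{Voevodsky}. Thus $\re(G_r)\simeq\mathcal G_r(\RR)$.

By the Iwasawa decomposition, $\mathcal G_r(\RR)$ retracts onto the polynomial loops in $\mathrm{SU}(r)$ that commute with conjugation. Quillen's theorem says that these are equivalent to all continuous such loops \cite{Mitchell}. Hence $\re(G_r)\to\Omega_\RR\SL_r$ is an equivalence of groups.

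The space $\Omega_\RR(\A^{n+1}\sm0)$ is the fiber of the null map $\Sph n\to\Sph{2n+1}$. It is connected, so it is the homotopy quotient of $\Omega_\RR\SL_{n+1}$ by $\Omega_\RR\SL_n$. Since $Y\simeq G_{n+1}/G_n$, the first claim follows. The second follows from the classical James Splitting.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:splitting}]
We may assume that $k$ is a prime field. Choose maps $\varphi_m$ of degree $1$, and let
\[
\Phi\colon\bigvee_{m\geq1}\PP^1\wedge X^{\wedge m}\to\PP^1\wedge Y
\]
be their sum. Both sides are simply connected. By Theorem~\ref{thm:divided}, the cofiber of $\Sigma^\infty\Phi$ is cellular and has trivial motive. If $k$ is finite, Lemma~\ref{lem:conservative}(1) and the Whitehead Theorem finish the proof.

Let $k=\QQ$. By Lemma~\ref{lem:real}, each $\varphi_m$ also has a \emph{real degree} $d$, given by its effect on the homology group $H_{nm+1}$ of the real realizations. By Lemma~\ref{lem:conservative}(2), it suffices to modify $\varphi_m$ so that its degree remains $1$ and $d$ becomes a power of $2$.

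For a pointed connected motivic space $V$ over $\QQ$, the telescope of $\rho\wedge V$ is the real \'etale localization of $V$, and real \'etale motivic spaces over $\QQ$ are just spaces \cite{ABEH}. Thus real realization gives
\[
\colim_N\,[\Sph l,\Gm^{\wedge N}\wedge V]\cong\pi_l\,\re(V).
\]
Take $V=\PP^1\wedge Y$ and $l=nm+1$. Represent the inclusion of the summand $\Sph l$ by a map $\Sph l\to\Gm^{\wedge N}\wedge V$. Smash it with $\Gm^{\wedge l}$, and compose $N+l$ times with the Hopf map $\eta\colon\Gm\wedge\PP^1\to\PP^1$. We obtain a map $\psi\colon\PP^1\wedge X^{\wedge m}\to V$ of degree $0$ and real degree $\pm2^{N+l}$.

For integers $y$ and $z$, the map
\[
\big(1+y(1-\langle-1\rangle)\big)\varphi_m+z\psi
\]
has degree $1$ and real degree $(1+2y)d\pm2^{N+l}z$. If $d=0$, take $z=\pm1$. Otherwise, choose $1+2y$ inverse to the odd part of $d$ modulo $2^{N+l}$. A suitable $z$ then makes the real degree a power of $2$.
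\end{proof}

Finally, we show that the $\Gm$-suspension in Theorem~\ref{thm:splitting} and the hypothesis in Theorem~\ref{thm:model} cannot be omitted.

\begin{prop}\label{prop:sharp}
Let $k\subset\RR$ and let $n$ be even. Then there is no $j\geq0$ for which $\Sigma^jY\simeq\bigvee_{m\geq1}\Sigma^jX^{\wedge m}$. In particular, $Y$ is not equivalent to $\J X$.
\end{prop}

\begin{proof}
Given such an equivalence, the $j$-fold suspension of $\gamma^2$ is pulled back along a map $\Sigma^jY\to\Sigma^j\Sph{4n,2n}$. The map from the real to the complex realization of this sphere is $\Sph{2n+j}\to\Sph{4n+j}$, which is null. So the Betti class of $\gamma^2$ restricts to zero on $\re(Y)$.

However, the Betti class of $\gamma$ is pulled back from a generator of $H^{2n}(\Omega\Sph{2n+1})$. Under Lemma~\ref{lem:real}, the composite
\[
\Omega\Sph{2n+1}\to\re(Y)\to\Omega\Sph{2n+1}
\]
sends a loop $\ell$ to $\ell\cdot\bar\ell^{-1}$. Conjugation has degree $(-1)^{n+1}=-1$ on $\Sph{2n+1}$, so this composite multiplies the generator by $2$. Hence $\gamma^2$ restricts to four times the square of the generator, which is nonzero.
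\end{proof}

\begin{thebibliography}{99}

\bibitem{ABEH} A. Asok, T. Bachmann, E. Elmanto, and M. J. Hopkins, \emph{Unstable motivic and real-\'etale homotopy theory}, arXiv:2501.15651.

\bibitem{ABH22} A. Asok, T. Bachmann, and M. J. Hopkins, \emph{On the Whitehead theorem for nilpotent motivic spaces}, arXiv:2210.05933.

\bibitem{ABH23} A. Asok, T. Bachmann, and M. J. Hopkins, \emph{On $\PP^1$-stabilization in unstable motivic homotopy theory}, arXiv:2306.04631.

\bibitem{AFH} A. Asok, J. Fasel, and M. J. Hopkins, \emph{Localization and nilpotent spaces in $\A^1$-homotopy theory}, Compos. Math. \textbf{158} (2022).

\bibitem{AHW} A. Asok, M. Hoyois, and M. Wendt, \emph{Affine representability results in $\A^1$-homotopy theory, II: Principal bundles and homogeneous spaces}, Geom. Topol. \textbf{22} (2018).

\bibitem{AWW} A. Asok, K. Wickelgren, and B. Williams, \emph{The simplicial suspension sequence in $\A^1$-homotopy}, Geom. Topol. \textbf{21} (2017).

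\bibitem{Bac18} T. Bachmann, \emph{On the conservativity of the functor assigning to a motivic spectrum its motive}, Duke Math. J. \textbf{167} (2018).

\bibitem{Bac19} T. Bachmann, \emph{Affine Grassmannians in $\A^1$-homotopy theory}, Selecta Math. \textbf{25} (2019); arXiv:1801.08471.

\bibitem{BH} T. Bachmann and M. J. Hopkins, \emph{Motivic Eilenberg--Mac Lane spaces at the characteristic}, arXiv:2611.02320.

\bibitem{Bott} R. Bott, \emph{The space of loops on a Lie group}, Michigan Math. J. \textbf{5} (1958).

\bibitem{DH} S. Devalapurkar and P. Haine, \emph{On the James and Hilton--Milnor splittings, and the metastable EHP sequence}, Doc. Math. \textbf{26} (2021); arXiv:1912.04130.

\bibitem{Hill} M. A. Hill, \emph{On the algebras over equivariant little disks}, arXiv:1709.02005.

\bibitem{Hoyois} M. Hoyois, \emph{A quadratic refinement of the Grothendieck--Lefschetz--Verdier trace formula}, Algebr. Geom. Topol. \textbf{14} (2014).

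\bibitem{James1} I. M. James, \emph{Reduced product spaces}, Ann. of Math. \textbf{62} (1955).

\bibitem{James2} I. M. James, \emph{On the suspension sequence}, Ann. of Math. \textbf{65} (1957).

\bibitem{Lindel} H. Lindel, \emph{On the Bass--Quillen conjecture concerning projective modules over polynomial rings}, Invent. Math. \textbf{65} (1981).

\bibitem{Mitchell} S. A. Mitchell, \emph{Quillen's theorem on buildings and the loops on a symmetric space}, Enseign. Math. \textbf{34} (1988).

\bibitem{Morel} F. Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.

\bibitem{MV} F. Morel and V. Voevodsky, \emph{$\A^1$-homotopy theory of schemes}, Publ. Math. IH\'ES \textbf{90} (1999).

\bibitem{Voevodsky} V. Voevodsky, \emph{Unstable motivic homotopy categories in Nisnevich and cdh-topologies}, J. Pure Appl. Algebra \textbf{214} (2010).

\bibitem{WW} K. Wickelgren and B. Williams, \emph{The simplicial EHP sequence in $\A^1$-algebraic topology}, Geom. Topol. \textbf{23} (2019); arXiv:1411.5306.

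\end{thebibliography}

\end{document}
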